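# Kähler–Ricci flow on a toric manifold in an arbitrary Kähler class

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that on a compact toric manifold of any dimension, the Kähler–Ricci flow with any $(S^1)^n$-invariant initial metric, in any Kähler class, develops a singularity of Type I. Every blow-up limit is a shrinking Kähler–Ricci soliton determined by a face of the limiting moment polytope. Both facts follow from a uniform comparison of the flow with the Guillemin metrics of the shrinking polytopes. This comparison persists through all later singular times, until the polytope collapses.

## 0. Introduction

Let $M$ be a compact toric manifold of complex dimension $n$. "Invariant" will mean invariant under $(S^1)^n$. Let $g(t)$, $0\le t<T$, be the maximal solution of
$$\partial_t\omega=-\mathrm{Ric}(\omega)$$
with an invariant initial metric. We assume nothing about $c_1(M)$ or the Kähler class. The moment polytope of $g(t)$ is
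$$P_t=\{y\in\mathbb R^n:\ \ell_i(y,t):=\nu_i\cdot y+a_i-t\ge0,\ i=1,\dots,d\},$$
and $g(t)$ is described by its symplectic potential $\varphi(\cdot,t)$ on $P_t$. The Hessian of Guillemin's potential $\sum\ell_i\log\ell_i$ is
$$G=\sum_i\frac{\nu_i\otimes\nu_i}{\ell_i}.$$

For a face $F$ of $P_T$, possibly $P_T$ itself, let $I_F$ be the set of $i$ with $\ell_i(\cdot,T)=0$ on $F$. Let $V_F$ be the span of the corresponding $\nu_i$. The polyhedron
$$Q_F=\{h\in V_F^*:\ \nu_i\cdot h+1\ge0,\ i\in I_F\}$$
defines a toric manifold $N_F$, in general non-compact, of dimension $n-\dim F$.

**Main Theorem.** *For any invariant initial Kähler metric on $M$ the following hold.*

*(1) There is a constant $C$ such that for all $t\in[0,T)$,*
$$C^{-1}G\le D^2\varphi\le CG.\tag{0.1}$$

*(2) The singularity is of Type I: $|\mathrm{Rm}|\le C/(T-t)$.*

*(3) Each $N_F$ carries a complete shrinking Kähler–Ricci soliton which depends only on $Q_F$. For any $p_j\in M$ and $\tau_j\downarrow0$, a subsequence of $(M,\tau_j^{-1}g(T+\tau_js),p_j)$, $s<0$, converges smoothly to the soliton flow on $N_F\times\mathbb C^{\dim F}$ for some face $F$, and every face occurs. If $p_j=p$ is fixed, then the moment image of $p$ converges as $t\to T$, and $F$ is the face containing the limit in its relative interior.*

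*The same is true on compact toric orbifolds.*

If $[\omega_0]=2\pi c_1(M)$, then $P_T$ is a point and $N_F=M$. In this case (3) is the theorem of Zhu [Zh], which reproves the existence theorem of Wang and Zhu [WZ]. In that class the symmetry assumption was later removed ([TZ], [DS]).

In other classes, Type I bounds for the full curvature tensor were known in three situations:

- on Kähler surfaces ([CHM], [CCHZ], [XZ], after the toric example of [BCCD]);
- under Calabi symmetry and related bundle ansätze ([JST], [FT]);
- on Fano bundles with Kähler–Einstein fibre ([JS2], where soliton fibres are also announced).

Jian and Song [JS1] recently proved the Type I bound for the scalar curvature of every finite time Kähler–Ricci flow. The bound for the full curvature fails in general [LTZ]. The Main Theorem gives it for all toric contractions and fibrations in all dimensions, and the proof does not use these works. That Type I blow-ups at a fixed point are solitons is known from [EMT]. Part (3) identifies them and allows moving base points.

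**Corollary 0.1.** *Let $Q=\{\nu_i\cdot h+1\ge0\}$, $\nu_i\in\mathbb Z^k$, be a simple polyhedron with a vertex. Then the toric manifold or orbifold of $Q$ carries a complete shrinking Kähler–Ricci soliton with bounded curvature. Unless it is flat, this soliton is a singularity model of a flow on a compact toric orbifold.*

Existence of a complete soliton on every smooth toric Fano fibration is due to Collins, Huang, Tong and Xu [CHTX]; see also [WaZ]. The corollary adds the curvature bound and the realization by a flow.

The polytopes $P_t$ make sense beyond $T$, and their normal fans run through the toric minimal model program with scaling (cf. [GW]). Song and Tian [ST] proposed that the flow should carry out this program. Let $0=T_0<T_1=T<\dots<T_N$ be the $t$-coordinates of the vertices of the polytope $\{(y,t):t\ge0,\ y\in P_t\}$. On each interval $(T_m,T_{m+1})$ the normal fan of $P_t$ is constant and defines a toric variety $M_m$. At time $T_N$ the interior of $P_t$ disappears. Put
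$$\rho(y,t)=\min\{\sigma:\ \text{the }\nu_i\text{ with }\ell_i(y,t)\le\sigma\text{ are linearly dependent}\}.$$

**Theorem 0.2.** *In any Kähler class, $\varphi$ extends uniquely to a smooth solution of $\varphi_t=\log\det D^2\varphi$ on $\{0\le t<T_N,\ y\in\operatorname{int}P_t\}$ satisfying (0.1). For $t\in(T_m,T_{m+1})$, the corresponding Kähler–Ricci flow on the open orbit of $M_m$ satisfies*
$$|\mathrm{Rm}|\le C/\min(\rho,\,t-T_m).$$
*If the Kähler class lies outside finitely many hyperplanes, then every $M_m$ is an orbifold on which the flow is smooth. In that case $|\mathrm{Rm}|\le C/\min(t-T_m,T_{m+1}-t)$, and part (3) of the Main Theorem holds at every $T_{m+1}$.*

We have not been able to remove the invariance of the initial metric. It is used from Lemma 1.1 on.

The main point is the upper bound in (0.1). We insert $e^{-\varphi}$, localized in some of the angles, into Perelman's entropy inequality. This controls $D^2\varphi$ in the directions normal to the nearby facets, provided the other directions are already controlled. An induction over sets of facets closes the argument. The identification of the limits uses the Ding functional and Prékopa's theorem, as in [BB], [CK], [Ci].

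Section 1 reduces the flow to a real Monge–Ampère flow and proves the lower bound in (0.1). The upper bound is proved in Sections 2 and 3, and the curvature estimate in Section 4. The proof of the Main Theorem is completed in Section 5. Theorem 0.2 is proved in Section 6.

## 1. The real Monge–Ampère flow and an estimate of Perelman

We allow $M$ to be an orbifold. Then $\nu_i$ is the primitive inward normal multiplied by the order of the isotropy group of the divisor, and we compute in uniformizing charts. We write $A\simeq B$ for $C^{-1}B\le A\le CB$.

On the open orbit take logarithmic coordinates $x/2+\sqrt{-1}\theta$ and write $\omega=\sqrt{-1}\partial\bar\partial u(x)$. The moment map is $y=Du$, and $\varphi$ is the Legendre transform of $u$. Put $H=D^2u=(D^2\varphi)^{-1}$. We use the Riemannian metric
$$g=D^2\varphi(dy,dy)+4H(d\theta,d\theta),\qquad d\mathrm{vol}=2^n\,dy\,d\theta,$$
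for which the flow reads $\partial_tg=-2\mathrm{Ric}(g)$.

By [Gu] and [Ab], a function $\varphi$ defines a smooth metric on $M$ if and only if $\varphi-\sum\ell_i\log\ell_i$ is smooth on the closed polytope and $D^2\varphi\simeq G$. The flow is equivalent to $u_t=\log\det D^2u$, that is, to
$$\varphi_t=\log\det D^2\varphi.\tag{1.1}$$
It exists as long as its class is Kähler [TZh], that is, as long as $\rho>0$ on $P_t$. The function $\min_{P_t}\rho$ is piecewise linear in $t$, so
$$\rho\ge c(T-t).\tag{1.2}$$

Let $\Box=\partial_t-\Delta$ be the heat operator of the flow. For invariant functions, written in the variables $(y,t)$,
$$\Box f=f_t-H_{\alpha\beta}f_{\alpha\beta},\qquad|\nabla f|^2=H(Df,Df).$$
The scalar curvature is $R=-\partial_\alpha\partial_\beta H_{\alpha\beta}=-u_{tt}$. Differentiating (1.1) gives
$$\Box\ell_i=-1,\qquad\Box\varphi_t=0,\qquad\Box(e\cdot x)=0,\qquad|\nabla(e\cdot x)|^2=\varphi_{ee}\quad(e\in\mathbb R^n).$$
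If $\Box f$ is constant, Bochner's formula gives $\Box|\nabla f|^2=-2|\nabla^2f|^2$. In particular $\Box\varphi_{ee}\le0$.

The first lemma is the toric form of an estimate familiar under Calabi symmetry (cf. [SW]).

**Lemma 1.1.** *The functions $q_i=|\nabla\ell_i|^2/\ell_i$ satisfy*
$$\Box q_i\le q_i(1-q_i)/\ell_i,\qquad\Box(\log\ell_i+q_i)\le0.\tag{1.3}$$
*Consequently there is $K\ge1$, depending only on the initial values of the $q_i$, such that*
$$q_i\le K,\qquad\text{and hence}\qquad D^2\varphi\ge G/(dK).\tag{A}$$

*Proof.* Drop the index. Bochner's formula gives
$$\Box q=\frac q\ell-\frac2\ell\Big|\nabla^2\ell-\frac{d\ell\otimes d\ell}{\ell}\Big|^2.$$
Since $\ell$ is a Killing potential, $\nabla^2\ell$ is $J$-invariant. The $J$-anti-invariant part of $d\ell\otimes d\ell/\ell$ has squared norm $q^2/2$. This gives the first inequality. The second follows because $\Box\log\ell=(q-1)/\ell$.

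The function $q$ is smooth on $M$ and equals $1$ where $\ell=0$. So the maximum principle bounds it. Finally, $(\nu\cdot e)^2\le H(\nu,\nu)\varphi_{ee}\le K\ell\varphi_{ee}$. ∎

By (1.3), we can use the maximum principle without any condition on $\partial P_t$.

**Lemma 1.2.** *Let $\varphi$ solve (1.1) in the interior, with bounded $q_i$. Let*
$$\mathcal D=\{t_1\le t\le t_2,\ y\in\operatorname{int}P_t,\ \Theta(y)\le1\},$$
*where $\Theta$ is continuous, possibly zero. Suppose that $f$ is smooth and bounded above on $\mathcal D$, that $\Box f\le0$ where $f>0$, and that $f\le0$ where $t=t_1$ or $\Theta=1$. Then $f\le0$ on $\mathcal D$.*

*Proof.* For large $C$, the function $\Omega=C-\sum(\log\ell_i+q_i)$ is a nonnegative supersolution which tends to $+\infty$ at $\partial P_t$. Hence $f-\varepsilon(\Omega+t-t_1)$ cannot have a positive supremum. ∎

For $\sigma>0$ and $\int v^2\,d\mathrm{vol}=1$ put
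$$W(t,v,\sigma)=\int\big[\sigma(4|\nabla v|^2+Rv^2)-v^2\log v^2\big]\,d\mathrm{vol}-n\log\sigma .$$
Perelman [Pe, §3] proved that $W$ is nondecreasing in $t$ when $v^2$ solves the conjugate heat equation and $\sigma+t$ is constant. At $t=0$ it is bounded below for bounded $\sigma$, by the Sobolev inequality. Let $\sigma_0$ be an upper bound for all the $\ell_i$ on $P_0$. We obtain the following.

**Lemma 1.3 (Perelman).** *There is $\kappa$ such that for all $t$, all $\sigma\le\sigma_0$, and all normalized $v$ with compact support in the open orbit,*
$$W(t,v,\sigma)\ge-\kappa.\tag{B}$$

We shall often use the *greedy basis* at a point $(y,t)$. Order the indices so that the values $\ell_i(y,t)$ increase. Keep those $\nu_i$ which are not in the span of their predecessors. This gives a basis $\nu_{i_1},\dots,\nu_{i_n}$, with values $b_m=\ell_{i_m}(y,t)$ and dual basis $e_1,\dots,e_n$. Only finitely many bases occur.

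The vector $e_m$ annihilates every $\nu_i$ preceding $\nu_{i_m}$. Each $\nu_i$ is a combination of those $\nu_{i_m}$ with $b_m\le\ell_i$. Therefore
$$G\simeq\sum_m\frac{\nu_{i_m}\otimes\nu_{i_m}}{b_m}.\tag{1.4}$$

## 2. An interior estimate

In this section and the next, $\varphi$ is any smooth strictly convex solution of (1.1) in the interior which satisfies (A) and (B). We first recall Bernstein's estimate.

**Lemma 2.1.** *Let $\zeta$ be a cutoff function vanishing near the parabolic boundary of a region, with $0\le\zeta\le1$ and $|\nabla\zeta|+|\Box\zeta|\le C$. If $\Box f=0$ and $|f|\le L$ in the region, then $\zeta|\nabla f|\le C'L$.*

*Proof.* By Bochner's formula, $\Box(\zeta^2|\nabla f|^2)\le C_1|\nabla f|^2$. Also $\Box|f|^2=-2|\nabla f|^2$. Apply the maximum principle to $\zeta^2|\nabla f|^2+C_1|f|^2$. ∎

Fix an interior point $(y_0,t_0)$ and its greedy basis. For $r>0$ introduce coordinates
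$$y=y_0+\sum_m\sqrt{rb_m}\,h_me_m,\qquad t=t_0+rs,\qquad\tilde\varphi=\varphi/r+s\sum_m\log b_m .\tag{2.1}$$
Then $\tilde\varphi(h,s)$ solves (1.1), up to a constant which we absorb into the last term. It describes the rescaled flow $r^{-1}g$.

There is $c_0\in(0,1)$, depending only on the $\nu_i$, with the following property. If $r\le c_0\min_i\ell_i(y_0,t_0)$, then each $\ell_i$ stays within a factor $2$ of $\ell_i(y_0,t_0)$ on the cylinder
$$\mathcal C=\{|h|\le1,\ -1\le s\le0\}.$$
By (A) and (1.4), we then have $D^2\tilde\varphi\ge c\,\mathrm{Id}$ on $\mathcal C$.

**Proposition 2.1.** *Let $r\le c_0\min_i\ell_i(y_0,t_0)$, $r\le t_0$ and $1\le k\le n$. Suppose that $\varphi_{e_me_m}\le A_1/b_m$ on $\mathcal C$ for all $m>k$. Then*
$$D^2\varphi\le C\,(b_k/r)^{4n}\,G\quad\text{at }(y_0,t_0),$$
*where $C$ depends only on the $\nu_i$, $K$, $\kappa$ and $A_1$.*

*Proof.* Write $B_R=\{|h|<R\}$ and $\tilde H=(D^2\tilde\varphi)^{-1}\le C$. In the first two steps $s$ is fixed.

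*Step 1: an integral bound.* For $a\in B_{1/2}$, let $\varphi_a\ge0$ be $\tilde\varphi$ minus its tangent plane at $a$. We claim that
$$\int_{B_1}e^{-\varphi_a}\,dh\ge\varepsilon:=c\,(r/b_k)^{n/2}.\tag{2.2}$$

Choose $\zeta\in C_c^\infty(B_1)$ with $0\le\zeta\le1$ and $\zeta=1$ on $B_{3/4}$. Put
$$Z=\int\zeta^2e^{-\varphi_a}dh,\qquad f=\zeta^2e^{-\varphi_a}/Z.$$
The homothety with centre $a$ and ratio $1/6$ maps $B_1$ into $B_{3/4}$. By convexity it divides $\varphi_a$ by at least $6$. Hence $\int_{B_1}e^{-\varphi_a/6}\le6^nZ$, and so $\int_{B_1}(1+\varphi_a)e^{-\varphi_a}\le CZ$. This gives
$$-\int f\log f\,dh\le\log Z+C.$$
For the rescaled metric, two integrations by parts give
$$\int(4|\nabla\sqrt f|^2+Rf)\,dh=-\int f\tilde H_{\alpha\beta}(\log f)_{\alpha\beta}\,dh=n+\frac2Z\int\tilde H_{\alpha\beta}(\zeta_\alpha\zeta_\beta-\zeta\zeta_{\alpha\beta})e^{-\varphi_a}dh\le C.$$

Next we localize in the angles. Let $N_0$ be a fixed integer with $N_0e_m\in\mathbb Z^n$, and put $\theta_m=N_0e_m\cdot\theta$ for $m>k$. These angles are independent and uniformly distributed on the torus. By hypothesis,
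$$|\nabla\theta_m|_g^2=N_0^2\varphi_{e_me_m}/4\le C/b_m.$$
Let $\gamma_m$ be a fixed bump function, rescaled to an arc of length $\sqrt{r/b_m}$ and to mean square $1$. The mean of $(\gamma_m')^2$ is at most $Cb_m/r$. The mean of $\gamma_m^2\log\gamma_m^2$ is at least $\frac12\log(b_m/r)-C$.

Apply (B) with $\sigma=r$ to the normalized multiple of $\sqrt f\prod_{m>k}\gamma_m(\theta_m)$. The $y$- and $\theta$-directions are orthogonal, so the gradient and curvature terms are bounded. Since $dy\simeq\prod_m\sqrt{rb_m}\,dh$, we get
$$n\log r\le C+\log Z+\frac12\sum_m\log(rb_m)-\frac12\sum_{m>k}\log(b_m/r).$$
Thus $Z\ge c\prod_{m\le k}(r/b_m)^{1/2}$, which proves (2.2).

*Step 2: oscillation of the gradient.* Let $L$ be the diameter of the connected set $D\tilde\varphi(B_{1/2})$. For any $N$ there are points $a_1,\dots,a_N\in B_{1/2}$ whose gradients are mutually at least $L/N$ apart. Put $f_j=e^{-\varphi_{a_j}}\le1$.

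For $i\ne j$, the function $\varphi_{a_i}-\varphi_{a_j}$ is affine with slope at least $L/N$. Therefore
$$\int_{B_1}f_if_j\le\int_{B_1}e^{-|\varphi_{a_i}-\varphi_{a_j}|}\le CN/L.$$
By (2.2) and the Cauchy–Schwarz inequality,
$$N^2\varepsilon^2\le C\int_{B_1}\Big(\sum f_j\Big)^2\le C(N+N^3/L).$$
Taking $N$ to be a large multiple of $\varepsilon^{-2}$ gives $L\le C\varepsilon^{-4}$.

*Step 3: the second derivatives.* By Step 2 and the divergence theorem, $\int_{B_{1/2}}\operatorname{tr}D^2\tilde\varphi\le C\varepsilon^{-4}$ for every $s$. Since $D^2\tilde\varphi\ge c\,\mathrm{Id}$, equation (1.1) gives $|\tilde\varphi_s|\le C+\operatorname{tr}D^2\tilde\varphi$.

It follows that the mean of $D\tilde\varphi$ against a fixed bump function in $B_{1/2}$ has $s$-derivative at most $C\varepsilon^{-4}$. So the oscillation of $D\tilde\varphi$ on $B_{1/2}\times[-1,0]$ is at most $C\varepsilon^{-4}$. Apply Lemma 2.1 to the components of $D\tilde\varphi$, minus constants. This gives $D^2\tilde\varphi(0,0)\le C\varepsilon^{-8}\,\mathrm{Id}$. By (1.4), this is the assertion. ∎

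## 3. The $C^2$-estimate

**Proposition 3.1.** *Let $\varphi$ solve (1.1) in the interior for $0\le t<T'$, and satisfy (A) and (B). Suppose that $D^2\varphi\le A(t')G$ on $[0,t']$, with some finite $A(t')$, for each $t'<T'$. Fix $t_*\in(0,T')$. Then $D^2\varphi\le CG$ on $[0,T')$, where $C$ depends only on the $\nu_i$, $K$, $\kappa$, $\sigma_0$, $t_*$ and $A(t_*)$.*

*Proof.* For a proper subset $I\subset\{1,\dots,d\}$ put
$$\sigma_I=\min_{j\notin I}\ell_j,\qquad\bar\sigma_I=\max_{i\in I}\ell_i,\qquad w_I=\frac1{\sigma_I}\Big(1+\frac{\bar\sigma_I}{\sigma_I}\Big)^{4n},$$
with $\bar\sigma_\emptyset=0$. We prove by downward induction on $|I|$ that
$$\varphi_{ee}\le Cw_I\quad\text{for all unit vectors }e\text{ with }\nu_i\cdot e=0\ (i\in I).\tag{3.1}$$

This is enough. At any point, take $I$ to be the set of indices preceding $i_m$. Then $\bar\sigma_I\le\sigma_I=b_m$, so $\varphi_{e_me_m}\le C/b_m$. Now (1.4) gives $D^2\varphi\le CG$.

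Statement (3.1) is empty when the $\nu_i$, $i\in I$, span $\mathbb R^n$. Fix $I$ and $e$, and assume (3.1) for all larger sets. Note that $G(e,e)\le C/\sigma_I$. Thus (3.1) holds for $t\le t_*$, and for each $t'<T'$ the number
$$A=\sup_{t\le t'}\varphi_{ee}/w_I$$
is finite. We must bound $A$ independently of $t'$.

Fix $(y_0,t_0)$ with $t_*\le t_0\le t'$. Let $\lambda_i$, $\sigma$, $\bar\sigma$, $w_0$ be the values of $\ell_i$, $\sigma_I$, $\bar\sigma_I$, $w_I$ at this point. Choose $j_0\notin I$ with $\lambda_{j_0}=\sigma$. Let $0<\delta<\varepsilon\le\min(1/8,\,t_*/2\sigma_0)$ be constants to be fixed, and put
$$t_1=t_0-\varepsilon\sigma,\qquad\Theta=64\sum_i\frac{(\nu_i\cdot(y-y_0))^2}{(\lambda_i+\sigma)^2},\qquad\mathcal D=\{t_1\le t\le t_0,\ \Theta\le1\}.$$
On $\mathcal D$ we have $|\ell_i-\lambda_i|\le(\lambda_i+\sigma)/4$. Hence on $\mathcal D$,
$$\sigma/2\le\sigma_I\le3\sigma/2,\qquad w_I\le C_1w_0,\qquad\Box\Theta\ge-C_2/\sigma,$$
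where the last inequality uses (A). The constants $C_1$ and $C_2$ do not depend on $\varepsilon$, $\delta$ or $A$.

*The initial time.* Let $(y_1,t_1)\in\mathcal D$ be a point where all $\ell_i\ge\delta\sigma$. Take the greedy basis at this point, and put $r=c_0\delta\sigma$. Let $k\ge1$ be the largest index with
$$b_k\le\max_{i\in I\cup\{j_0\}}\ell_i(y_1,t_1).$$
Then $b_k\le2(\sigma+\bar\sigma)$.

For $m>k$, the set $I'$ of indices preceding $i_m$ contains $I\cup\{j_0\}$, and $e_m$ annihilates $\nu_i$ for $i\in I'$. Moreover $w_{I'}\le C/b_m$ on the cylinder $\mathcal C$. By the induction hypothesis, $\varphi_{e_me_m}\le C/b_m$ on $\mathcal C$. So Proposition 2.1 applies and gives
$$\varphi_{ee}(y_1,t_1)\le C(\delta)(1+\bar\sigma/\sigma)^{4n}G(e,e)\le C(\delta)w_0.\tag{3.2}$$

*Propagation.* Put $s=t-t_1+\delta\sigma$ and
$$\beta_i=\Big(\frac{\delta\sigma}s\Big)^{1/K}\exp\Big(-\frac{\ell_i}{Ks}\Big).$$
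A direct computation gives
$$\Box\beta_i=\frac{\beta_i\ell_i}{Ks^2}\Big(1-\frac{q_i}K\Big)\ge0.$$
At $t=t_1$ we have $3\beta_i\ge1$ wherever $\ell_i\le\delta\sigma$. We claim that on $\mathcal D$,
$$\varphi_{ee}\le C(\delta)w_0+C_1Aw_0\Big(\Theta+\frac{C_2(t-t_1)}\sigma+3\sum_i\beta_i\Big).$$
The left side is a subsolution bounded by $C_1Aw_0$, and the right side is a supersolution. The inequality holds where $\Theta=1$. It also holds at $t=t_1$, by (3.2) and the choice of the $\beta_i$. So the claim follows from Lemma 1.2.

At $(y_0,t_0)$ the claim gives
$$\varphi_{ee}/w_0\le C(\delta)+C_1\big(C_2\varepsilon+3d(\delta/\varepsilon)^{1/K}\big)A.$$
Choose $\varepsilon$, and then $\delta$, so that the coefficient of $A$ is at most $1/2$. Taking the supremum gives $A\le C+A/2$. This proves (3.1). ∎

Lemmas 1.1 and 1.3 and Proposition 3.1 prove part (1) of the Main Theorem.

## 4. Curvature estimates

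We now pass from (0.1) to estimates in holomorphic coordinates. Suppose that, after a parabolic rescaling and an affine change of $y$, the first $k$ of the functions $\ell_i$ are $y_m-t$, $1\le m\le k$. Put $\eta_m=y_m-t$ for $m\le k$, and $\eta_m=y_m$ for $m>k$. Write $|\eta|=\max|\eta_m|$. Let $x$ and $\theta$ be the corresponding linear coordinates, and put
$$z_m=e^{x_m/2+\sqrt{-1}\theta_m}\quad(m\le k),\qquad z_m=x_m/2+\sqrt{-1}\theta_m\quad(m>k).$$
These are holomorphic coordinates on the cover $\mathbb C^n$ of the toric chart $\mathbb C^k\times(\mathbb C^*)^{n-k}$.

**Lemma 4.1.** *Suppose that the flow is smooth for $-2\le t\le0$, with $R\ge-A$. Suppose that the box $\{|\eta|\le5;\ \eta_m\ge0\text{ for }m\le k\}$ meets no other facet, and that on it*
$$A^{-1}G_0\le D^2\varphi\le AG_0,\qquad G_0=\operatorname{diag}(1/\eta_1,\dots,1/\eta_k,1,\dots,1).$$
*Subtract an affine function so that $\varphi$ and $D\varphi$ vanish at $t=0$, $\eta=(1,\dots,1,0,\dots,0)$. Let $p$ be a point with $|\eta(p,0)|\le1$. Then on $\{|z-z(p)|\le c\}\times[-c,0]$ the metric is uniformly equivalent to the Euclidean one, and all its derivatives are bounded. The constants depend only on $n$, $A$ and the order of the derivative.*

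*Proof.* By (1.1),
$$|\varphi_t|\le C+\sum_{m\le k}|\log\eta_m|.$$
So $\varphi(\cdot,t)$ is bounded on a fixed interior ball. By convexity its gradient is bounded at the centre.

To estimate $x_m=\partial_m\varphi$ on the box, integrate $D^2\varphi$ along the coordinate directions, changing $\eta_m$ last. The mixed derivatives are $O(\eta_l^{-1/2})$, which is integrable. We get
$$-C-C|\log\eta_m|\le x_m\le C\quad(m\le k),\qquad|x_m|\le C\quad(m>k).$$
Let $\hat\varphi(\eta,t)$ denote $\varphi$ as a function of $(\eta,t)$. The bounds above show that $\hat\varphi$ is bounded, and that
$$|\hat\varphi(\eta,t)-\hat\varphi(\eta,0)|\le C|t|\log(1/|t|)\qquad(|\eta|\le3,\ |t|\le1/2).\tag{4.1}$$

For $m\le k$, the function $z_m$ is bounded and satisfies $\Box z_m=0$. Apply Lemma 2.1 with a cutoff depending on $\eta$ and $t$. The test function is invariant, so it attains its maximum. We get $|\nabla z_m|\le C$ on $\{|\eta|\le4,\ -1\le t\le0\}$. For $m>k$ the same bound follows from $\varphi_{mm}\le A$. Hence $g\ge c\,g_{\rm euc}$ on this set.

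For the opposite bound we use $u_{tt}=-R\le A$, which gives
$$\log\det D^2u(x,t)=u_t(x,t)\le u(x,t)-u(x,t-1)+A.$$
Estimate the Legendre transform $u(x,t-1)$ from below by using the point with the same coordinates $\eta=\eta(x,t)$. This gives
$$u(x,t)-u(x,t-1)\le\sum_{m\le k}x_m+\hat\varphi(\eta,t-1)-\hat\varphi(\eta,t)\le\sum_{m\le k}x_m+C.$$
In the coordinates $z$, the volume density is a constant times $e^{-\sum_{m\le k}x_m}\det D^2u$. It is therefore bounded above. So $g\simeq g_{\rm euc}$ on $\{|\eta|\le4,\ -1\le t\le0\}$.

It remains to fit a Euclidean cylinder into this set. Since $|\nabla\eta|\le C$, a Euclidean ball of radius $c$ about $p$ lies in $\{|\eta(\cdot,0)|\le2\}$. For fixed $x$, the point $\eta(x,t)$ maximizes the uniformly concave function $x\cdot\eta-\hat\varphi(\eta,t)$. By (4.1), it moves by less than $1$ for $-c\le t\le0$.

Finally, a Kähler–Ricci flow which is uniformly equivalent to the Euclidean metric on a cylinder has all derivatives bounded on smaller cylinders [ShW]. ∎

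**Proposition 4.1.** *Let $g(t)$ be an invariant flow on a compact toric orbifold for $t_1<t<t_2$, satisfying (0.1). Then*
$$|\nabla^j\mathrm{Rm}|\le C_j\min(\rho,\,t-t_1)^{-1-j/2},$$
*where $C_j$ depends only on $j$, the $\nu_i$ and the constant in (0.1).*

*Proof.* Fix $(p,t_0)$ with moment image $y_0$, and put $\rho'=\min(\rho(y_0,t_0),t_0-t_1)$. Let $\Lambda\ge4$ be a large constant. Among the numbers $\sigma=\Lambda^{-l}\rho'$, $1\le l\le d+1$, there is one such that no $\ell_i(y_0,t_0)$ lies in $(\sigma,\Lambda\sigma)$.

The $\nu_i$ with $\ell_i(y_0,t_0)\le\sigma$ are linearly independent. So they are the first $k$ vectors of the greedy basis. Rescale the flow by $\sigma^{-1}$ about $t_0$, and put
$$\eta_m=\ell_{i_m}/\sigma\quad(m\le k),\qquad\eta_m=\nu_{i_m}\cdot(y-y_0)/\sqrt{\sigma b_m}\quad(m>k).$$
On the box of Lemma 4.1, each remaining $\ell_i$ changes by at most $C(\sigma+\sqrt{\sigma\ell_i(y_0,t_0)})$. For large $\Lambda$ this is less than $\ell_i(y_0,t_0)/2$. By (0.1) and (1.4), the Hessian hypothesis of Lemma 4.1 holds. The maximum principle gives $R\ge-n/(t-t_1)$. So Lemma 4.1 applies. ∎

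Together with (1.2), this proves part (2) of the Main Theorem.

The proof gives one more estimate. The functions $\eta_m$ are Hamiltonians of the standard rotations and translations in the coordinates $z$. So their derivatives are bounded as well. For $t\ge T/2$ it follows that $|\Delta\ell_i|\le C+C\sqrt{\ell_i/(T-t)}$. Since $\Box\ell_i=-1$, at any fixed $p\in M$ we have
$$\Big|\frac d{dt}\sqrt{\ell_i(p,t)+T-t}\Big|\le\frac C{\sqrt{T-t}}.\tag{4.2}$$

## 5. Convergence of the flow

Let $p_j\in M$, $\tau_j\downarrow0$ and $t_j=T-\tau_j$. After passing to a subsequence, there is a set $I$ such that $\ell_i(p_j,t_j)/\tau_j$ is bounded for $i\in I$ and tends to $\infty$ for $i\notin I$. The moment image of $(p_j,t_j)$ satisfies the linear system
$$y\in P_T,\qquad\ell_i(y,T)=0\quad(i\in I)$$
up to an error $O(\tau_j)$. By compactness the system is solvable. By Hoffman's error bound for linear systems [Ho], it has a solution $y_j$ within distance $O(\tau_j)$ of that image. Then $\ell_i(y_j,T)/\tau_j\to\infty$ for $i\notin I$. So $y_j$ lies in the relative interior of a face $F$ with $I_F=I$.

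Write $Q=Q_F$, $N=N_F$ and $k=\dim V_F$. Near $y_j$, the polytope $P_t$ is a translate of $(T-t)Q\times\mathbb R^{n-k}$. Hence the fan of $N$ is a subfan of that of $M$, and $N\times(\mathbb C^*)^{n-k}$ is an open subset of $M$.

We may assume that the greedy basis at $(y_j,t_j)$ does not depend on $j$. It has $b_m=\tau_j$ for $m\le k$, and $b_m/\tau_j\to\infty$ for $m>k$. Use the coordinates (2.1) with $y_0=y_j$, $t_0=T$ and $r=\tau_j$, and write $h=(h',h'')\in\mathbb R^k\times\mathbb R^{n-k}$. The rescaled potentials $\varphi^j$ are defined on an exhaustion of
$$\{s<0,\ h'\in(-s)Q,\ h''\in\mathbb R^{n-k}\}.$$
On any compact subset and for large $j$, (0.1) gives, with a fixed constant,
$$D^2\varphi^j\simeq\sum_{i\in I}\frac{\nu_i\otimes\nu_i}{\nu_i\cdot h'-s}\oplus\mathrm{Id}.\tag{5.1}$$
Normalize $\varphi^j$ so that it vanishes with its gradient at $h=0$, $s=-1$. Lift the flows to the cover $N\times\mathbb C^{n-k}$. Nontrivial deck transformations translate $\theta''$ by amounts tending to infinity. So any compact set embeds in $M$ for large $j$.

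**Lemma 5.1.** *A subsequence converges locally smoothly on $N\times\mathbb C^{n-k}\times(-\infty,0)$ to a complete flow with $R\ge0$ whose potential satisfies (5.1). The points $p_j$ have lifts in a fixed compact set.*

*Proof.* Lemma 4.1 applies near every point $(h,s)$ of the closed domain, after changes of coordinates independent of $j$. The gradients $D\varphi^j$ are locally bounded in the interior. So the resulting charts differ from fixed toric charts by bounded translations in $x$. This gives uniform estimates on the sets where $h$ is bounded, and shows that these sets are bounded modulo translations in $\theta''$. In particular it gives the assertion about $p_j$.

Conversely, let a point range over a compact subset of the chart attached to a vertex $h^0$ of $(-s)Q$, with normals $\nu_1,\dots,\nu_k$. Then $x=\sum_{m\le k}x_m\nu_m+O(1)$ with $x_m\le C$. Its moment image $h$ maximizes $x\cdot h-\varphi^j(h)$. Comparison with $(h^0,0)$ gives $\varphi^j(h)\le C(1+|h|)$. By (5.1) and convexity, the $\varphi^j$ grow superlinearly, uniformly for large $j$. Hence $h$ is bounded, and the estimates hold on all compact sets.

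The limit is complete because $\sqrt{\ell_i}$ and $h''$ have bounded gradients. ∎

Let $\varphi$ now denote the limit potential.

**Lemma 5.2.** *We have $D^2\varphi=D^2\psi(h',s)\oplus B$, where $B$ is a constant matrix and $\psi$ solves (1.1) on $(-s)Q$.*

*Proof.* Let $B$ and $B'$ be the $h''h''$-blocks of $D^2\varphi$ and $H$. They are the Gram matrices of $\nabla x''$ and $\nabla h''$. We have $B'\ge B^{-1}$, with equality exactly where the mixed block of $D^2\varphi$ vanishes. For each vector $e$, the functions $B(e,e)$ and $B'(e,e)$ are bounded subsolutions on $N\times\mathbb C^{n-k}$.

Let $f$ be one of these functions, and put $m=\sup f$. The function
$$\Theta=\sum_{i\in I}(\nu_i\cdot h'-s)+|h''|^2$$
is proper in $h$ and satisfies $\Box\Theta\ge-C_3$. Let $m-\delta(s_1)$ be the maximum of $f(\cdot,s_1)$ on $\{\Theta\le4C_3|s_1|\}$. By the maximum principle, for $s\ge s_1$,
$$f\le m-\delta(s_1)+\delta(s_1)\frac{\Theta+C_3(s-s_1)}{4C_3|s_1|}.$$
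At any fixed point, the right side is at most $m-\delta(s_1)/2$ once $|s_1|$ is large. Therefore $\delta(s_1)\to0$ as $s_1\to-\infty$.

Consider the blow-downs $\lambda^{-1}\varphi(\lambda h',\sqrt\lambda h'',\lambda s)$ with $\lambda\to\infty$. They satisfy (5.1), so a subsequence converges as in Lemma 5.1. In the limit, each function $f$ attains its bound $m$ at $s=-1$. By the strong maximum principle it is constant for $s\le-1$. So the limit has constant blocks $B_\infty$ and $B'_\infty$ for $s\le-1$, and the original flow satisfies $B\le B_\infty$ and $B'\le B'_\infty$.

Consider a fixed point of $(S^1)^k$ in the blow-down limit. The tangent vectors there which are invariant and orthogonal to the $\theta''$-directions form a space of dimension $n-k$. The vectors $\nabla x''$ and $\nabla h''$ are dual bases of this space. Hence $B'_\infty=B_\infty^{-1}$. For the original flow we conclude that
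$$B^{-1}\le B'\le B_\infty^{-1}\le B^{-1}.$$
Thus $B=B_\infty$ and the mixed block vanishes. Equation (1.1) then separates. ∎

**Proposition 5.1.** *Up to an affine function, $\psi(h,s)=(-s)\chi_Q(h/(-s))$. Here $\chi_Q$ depends only on $Q$ and defines a shrinking Kähler–Ricci soliton on $N$.*

*Proof.* In this proof $h\in Q$ and $\ell_i=\nu_i\cdot h+1$. Let $\mathcal K$ be the set of smooth functions $\chi$ on $\operatorname{int}Q$ with
$$\chi(0)=0,\qquad D\chi(0)=0,\qquad D^2\chi\simeq\sum\nu_i\otimes\nu_i/\ell_i.$$
Let $u$ be the Legendre transform of $\chi\in\mathcal K$. Integration along rays gives
$$\chi\simeq\sum(\ell_i\log\ell_i-\ell_i+1),\qquad u\circ D\chi\simeq U:=\sum(\ell_i-1-\log\ell_i).\tag{5.2}$$
In particular $D\chi$ maps onto $\mathbb R^k$, $u$ is locally bounded, and $u\ge c|x|-C$. Moreover
$$|h|+|\log\det D^2\chi|\le C(1+U),\qquad\chi\le C(1+U)^2.$$
These bounds are uniform when the Hessian constant is fixed. They justify the differentiations and passages to the limit below.

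The function $\xi\mapsto\int_Qe^{-\xi\cdot h}dh$ is strictly convex. It is proper on the open cone where it is finite, because $0\in\operatorname{int}Q$. Let $\xi$ be its minimum point. Then the probability measure $\mu_Q$ proportional to $e^{-\xi\cdot h}dh$ has barycentre $0$.

Let $\mu_\chi$ be the image under $Du$ of the probability measure proportional to $e^{-u}dx$. It also has barycentre $0$, since $\int Du\,e^{-u}dx=0$. Its density is proportional to $e^w$, where
$$w=\log\det D^2\chi-u\circ D\chi.$$
The Ding functional
$$\mathcal F(\chi)=-\log\int e^{-u}dx+\int_Q\chi\,d\mu_Q$$
has first variation $\int\dot\chi\,(d\mu_Q-d\mu_\chi)$.

By Prékopa's theorem [Pr], $\mathcal F$ is convex along segments in $\mathcal K$. Hence any $\chi$ with $\mu_\chi=\mu_Q$ minimizes $\mathcal F$. Two minimizers give equality in the Prékopa–Leindler inequality. By [Du], their Legendre transforms then differ by a translation and a constant. By the normalization at $0$, they coincide. So $\mathcal F$ has at most one minimizer.

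Now write $\psi(h,s)=(-s)\chi(h/(-s),\varsigma)$ modulo affine functions, where $\varsigma=-\log(-s)\in\mathbb R$ and $\chi(\cdot,\varsigma)\in\mathcal K$. By (5.1) the Hessian constant is uniform in $\varsigma$. By Lemma 4.1 so are the interior estimates. Equation (1.1) says that $\chi_\varsigma$ equals $w$ minus its tangent plane at $0$. Affine functions integrate to zero against $d\mu_Q-d\mu_\chi$. Therefore
$$\frac{d\mathcal F}{d\varsigma}=-\int\log\frac{d\mu_\chi}{d\mu_Q}\,(d\mu_\chi-d\mu_Q)\le0.$$

By (5.2), $\mathcal F$ is bounded along the flow. So this derivative tends to $0$ along some sequence $\varsigma_j\to-\infty$. A subsequence of $\chi(\cdot,\varsigma_j)$ converges to some $\chi_Q\in\mathcal K$, and $\mu_{\chi_Q}=\mu_Q$ by Fatou's lemma. Thus $\chi_Q$ is the unique minimizer of $\mathcal F$. By monotonicity, $\mathcal F(\chi(\cdot,\varsigma))\le\mathcal F(\chi_Q)$ for every $\varsigma$. Hence $\chi(\cdot,\varsigma)=\chi_Q$.

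The identity $\mu_{\chi_Q}=\mu_Q$ reads
$$\log\det D^2u+u=\xi\cdot Du+\text{const}.$$
This is the soliton equation $\mathrm{Ric}(\omega)+\sqrt{-1}\partial\bar\partial(\xi\cdot h)=\omega$. ∎

*Proof of the Main Theorem.* Parts (1) and (2) were proved in Sections 3 and 4. The convergence in (3) follows from Lemmas 5.1 and 5.2 and Proposition 5.1. A given face $F$ occurs if we choose $p_j$ whose moment image at time $t_j$ is a fixed point of the relative interior of $F$.

For fixed $p$, (4.2) shows that each $\ell_i(p,t)$ converges as $t\to T$. It also shows that $\ell_i(p,t)=O(T-t)$ if the limit is zero. So $I$ is the set of $i$ for which the limit is zero, which identifies $F$. ∎

*Proof of Corollary 0.1.* If the $\nu_i$ are linearly independent, take the flat metric. Otherwise put
$$P_t=\{\nu_i\cdot y+T-t\ge0\text{ for all }i,\quad\nu_0\cdot y+1+T-t\ge0\},\qquad\nu_0=-\sum\nu_i,$$
and omit the last inequality if $Q$ is compact. For small $T$, these polytopes are compact and simple for $0\le t<T$. The time $T$ is singular, and $F=\{0\}$ is a face of $P_T$ with $Q_F=Q$. Apply the Main Theorem to the flow starting from the Guillemin metric of $P_0$. The curvature bound is inherited from (2). ∎

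## 6. The flow through singularities

Call $a=(a_i)$ *generic* if the equations $\ell_i=0$, $i\in J$, have no common solution whenever the vectors $(\nu_i,-1)$, $i\in J$, are linearly dependent. This excludes finitely many hyperplanes of Kähler classes.

Suppose that $a$ is generic and $\rho(y,t)=0$. Then the active normals satisfy a relation $\sum c_i\nu_i=0$ with $\sum c_i\ne0$. So $t$ is constant on the corresponding face of the space-time polytope, and $t$ is one of the $T_m$. Hence each $M_m$ is an orbifold. By piecewise linearity,
$$\rho\ge c\min(t-T_m,\,T_{m+1}-t)\qquad\text{on }(T_m,T_{m+1}).\tag{6.1}$$

We keep all $d$ functions $\ell_i$, including those which no longer define facets. We use the following two facts about solutions of (1.1) which satisfy (0.1).

- We have $|\varphi_t|\le C+C\sum|\log\ell_i|$. Since each $\ell_i$ decreases with unit speed, $\varphi$ is bounded.
- The equation is concave and locally uniformly parabolic in the interior. So we have interior estimates of all orders [Wa].

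**Lemma 6.1.** *For generic $a$, the flow extends to $[0,T_N)$. It is smooth on each $M_m$ and satisfies (0.1) with some constant.*

*Proof.* Suppose that the solution has been constructed up to a time $T_m<T_N$, and shift time so that $T_m=0$. It converges in the interior to a smooth function $\varphi(\cdot,0)$ with $D^2\varphi\simeq G$. For small $\delta>0$, define on $P_\delta\subset\operatorname{int}P_0$
$$\varphi^\delta(\cdot,\delta)=\varphi(\cdot,0)+\sum_i\big[(\ell_i\log\ell_i)(\cdot,\delta)-(\ell_i\log\ell_i)(\cdot,0)\big].$$
Since $G(\cdot,\delta)\ge G(\cdot,0)$, its Hessian is comparable to $G(\cdot,\delta)$ uniformly in $\delta$. So it defines a smooth metric on $M_m$. The flow $\varphi^\delta$ starting from this metric satisfies (A) uniformly, by Lemma 1.1.

For the upper bound, consider
$$\Psi=\varphi^\delta_t+\sum(\log\ell_i+q_i),\qquad\Pi(\ell)=\det G\cdot\prod\ell_i .$$
By (1.3), $\Psi$ is a subsolution, and it is bounded on compact time intervals. The polynomial $\Pi$ has nonnegative coefficients and degree at most one in each variable. By (1.4), it is comparable to the product of the $\ell_i$ outside the greedy basis.

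Fix $(y_0,t_0)$ with $\delta\le t_0\le T_{m+1}/2$, and put $\lambda_i=\ell_i(y_0,t_0)+t_0$. At time $\delta$,
$$\Psi\le C+\log\Pi(\ell)\le C+\log\Pi(\lambda)+\sum_i(\ell_i+t)/\lambda_i.$$
The last expression solves the heat equation. So Lemma 1.2 gives $\Psi(y_0,t_0)\le C+\log\Pi(\lambda)$.

Each $\ell_i$ outside the greedy basis at $(y_0,t_0)$ is at least $\rho$, and $\rho\ge ct_0$ by (6.1). Hence $\Pi(\lambda)\le C\,\Pi(\ell(y_0,t_0))$. This gives $\det D^2\varphi^\delta\le C\det G$. Together with (A), it gives (0.1) uniformly in $\delta$ for $t\le T_{m+1}/2$.

By the estimates of Section 4, a subsequence converges as $\delta\to0$ to a smooth flow on $M_m$ for $t>0$. In the interior, the limit joins the earlier solution continuously, with locally bounded $\varphi_t$ and $D^2\varphi$. So it is smooth across $t=0$ by [Wa]. The flow on $M_m$ continues up to $T_{m+1}$, and satisfies (0.1) by the Main Theorem. There are only finitely many steps. ∎

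To reach all classes, we need constants which do not degenerate when singular times come together.

**Lemma 6.2.** *The solution of Lemma 6.1 satisfies (A) and (B) on $[0,T_N)$, with constants depending only on the initial metric and an upper bound for $T_N$. They are locally uniform under smooth variations of the initial metric.*

*Proof.* Property (A) follows from Lemma 1.2 applied to $q_i-K$.

Next we show that $R\ge-C$, using a semiconcavity argument in the spirit of [GLZ]. Put
$$f(x,t)=u(x,t+\varepsilon)+u(x,t-\varepsilon)-2u(x,t).$$
By concavity of $\log\det$, we have $\Box f\le0$. The function $u$ differs by a bounded amount from the support function of $P_t$, which is concave in $t$. So $f$ is bounded above. For small $\varepsilon$ we have $f\le C\varepsilon^2$ at $t=\varepsilon$, where $C$ depends only on the initial scalar curvature. By Lemma 1.2 this holds at all later times. Hence $R=-u_{tt}\ge-C$.

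We now prove that $W(t,v,\sigma)\ge-\kappa$ for $\sigma\le\sigma_0+T_N-t$, by induction on the time intervals, without changing $\kappa$. Suppose that it holds for $t<T_m$. By interior convergence, it holds at $t=T_m$ for compactly supported $v$.

Given a test function $v$ at a time $t_1\in(T_m,T_{m+1})$, solve the conjugate heat equation backwards from $v^2$. The solution is bounded because $R\ge-C$. As $t\downarrow T_m$, a subsequence converges locally smoothly on the open orbit to a bounded positive function $v_0^2$ of integral one. Perelman's monotonicity and Fatou's lemma give
$$W(T_m,v_0,\sigma+t_1-T_m)\le W(t_1,v,\sigma).$$

Choose cutoffs $\zeta_\varepsilon=\prod_i\zeta(\log\ell_i/\log\varepsilon)$, where $\zeta=1$ on $(-\infty,1]$ and $\zeta=0$ on $[2,\infty)$. By (A),
$$\int|\nabla\zeta_\varepsilon|^2\le C/|\log\varepsilon|.$$
Since $v_0$ is bounded and $R\ge-C$, the value of $W$ on the normalized functions $\zeta_\varepsilon v_0$ tends to its value on $v_0$. The latter is therefore at least $-\kappa$. This proves the inductive step. ∎

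*Proof of Theorem 0.2.* Approximate $a$ by generic vectors $a^j$. Keep the smooth part $\varphi(\cdot,0)-\sum\ell_i\log\ell_i$ of the initial potential fixed, after extending it to a neighbourhood of $P_0$. By Lemmas 6.1 and 6.2 and Proposition 3.1, the corresponding solutions satisfy (0.1) with a constant independent of $j$. A subsequence converges in the interior to a smooth solution on $[0,T_N)$ which satisfies (0.1).

If $\varphi^1$ and $\varphi^2$ are two such solutions, their difference is bounded. By concavity, $\varphi^1-\varphi^2$ is a subsolution for the heat operator of $\varphi^2$. Lemma 1.2 gives $\varphi^1\le\varphi^2$. By symmetry, the two solutions agree.

The singular times of the approximating flows accumulate only at the $T_m$. So Proposition 4.1 applies to these flows, uniformly in $j$, on compact subintervals of $(T_m,T_{m+1})$. In the limit we get $|\mathrm{Rm}|\le C/\min(\rho,t-T_m)$.

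For generic $a$, the remaining assertions follow from Lemma 6.1, (6.1), and the Main Theorem applied to $M_m$. ∎
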